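# Reaction fronts in $mA+nB\to C$ particle systems at and above the critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random walks of two initially separated types on $\mathbf Z^d$ that react according to $mA+nB\to C$, with arbitrary fixed positive jump rates, densities and reaction rate. We prove the prediction of Cornell and Droz that the reaction front has the mean-field exponents and shape for $d>2/(m+n-1)$, and we compute the effective rate constant. For $m+n\ge3$ this leaves only the three-body reaction on the line. There we show that the front has a deterministic shape of width $(t\log t)^{1/4}$, and a Gaussian position on the larger scale $t^{1/4}(\log t)^{1/2}$.

## 1 Introduction and main results

Fix integers $m,n,d\ge1$, put $k=m+n$, and let $D_A,D_B,\lambda,a_\infty,b_\infty>0$. Particles of types $A$ and $B$ jump to each neighboring site of $\mathbf Z^d$ at rates $D_A$ and $D_B$. At every site the occupation numbers $A_t(x),B_t(x)$ also change by

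$$(A,B)\longrightarrow(A-m,B-n)\quad\text{at rate}\quad\lambda\binom Am\binom Bn .\tag{1}$$

Initially they are independent Poisson variables with means $ma_\infty1_{x_1<0}$ and $nb_\infty1_{x_1\ge0}$.

The usual description of this process is the mean-field system

$$\partial_ta=D_A\Delta a-\kappa a^mb^n,\qquad\partial_tb=D_B\Delta b-\kappa a^mb^n\tag{2}$$

for $a\approx A/m$ and $b\approx B/n$. Scaling arguments of Gálfi and Rácz [12], extended in [7, 14], show that in (2) the reaction should be confined to a front of width $t^\alpha$, in which the densities are of order $t^{-\gamma}$, where

$$\gamma=\frac1{k+1},\qquad\alpha=\frac12-\gamma .$$

For equal diffusion constants and densities this was proved by Schenkel, Wittwer and Stubbe [17] for $m=n=1$. Van Baalen, Schenkel and Wittwer [1] proved it for $m=n\ge4$ and data close to the asymptotic solution.

Whether (2) describes the particles is a separate question, since the densities in the front tend to zero. From a scaling analysis of steady fronts, Cornell and Droz [6] concluded that it does if

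$$d>d_c=\frac2{m+n-1}.$$

Cornell, Koza and Droz [8] conjectured the same threshold for the time-dependent problem. They also noted that logarithmic corrections are expected for $k=3$, $d=1$.

We know of no proof of these predictions in the literature. The closest results are of three kinds.

- Hydrodynamic limits of two-type systems give a Stefan problem on the scale $\sqrt t$, where the front has no width [11, 9].
- Kinetic limits give binary mass-action equations with effective rates when the initial density is tuned to the interaction range [15, 18, 13].
- Bramson and Lebowitz [4] determined the decay of spatially homogeneous $A+B$ systems with equal jump rates.

In (1) nothing is tuned, and the front has to be followed for an unbounded number of its own relaxation times. Moreover, for $k\ge3$ the usual monotone coupling fails, and for $D_A\ne D_B$ the conserved field $a-b$ satisfies no closed equation.

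To state the results we define some constants. Let $\xi\in\mathbf R$ and $j>0$ solve

$$D_Aa_\infty=j\int_{-\infty}^\xi e^{(\xi^2-r^2)/4D_A}dr,\qquad D_Bb_\infty=j\int_\xi^\infty e^{(\xi^2-r^2)/4D_B}dr .$$

There is exactly one solution, because the first integral increases in $\xi$ from $0$ to $\infty$ and the second decreases from $\infty$ to $0$. Let $p_s$ be the transition function of the walk with rate one to each neighbor, and put

$$G(T)=\int_0^T\sum_xp_{D_As}(x)^mp_{D_Bs}(x)^n\,ds,\qquad c_{mn}=\frac{m^mn^n}{m!\,n!}.$$

We call $d=1$, $k=3$ the *critical case*, and then write $D_1,D_2,D_3$ for the jump rates of the three reacting particles. The effective rate is

$$\kappa_t=\frac{c_{mn}\lambda}{1+\lambda G(\infty)}\quad(d>d_c),\qquad\kappa_t=\frac{16\pi\sqrt{D_1D_2+D_1D_3+D_2D_3}}{\log t}\quad(\text{critical case}).$$

The width $w$ and the density $\rho$ of the front are defined by $\rho/w=j/\sqrt t$ and $\kappa_t\rho^{k-1}w^2=1$. Thus

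$$w=(\kappa_tj^{k-1})^{-\gamma}\,t^\alpha .$$

Its shape is the unique nonnegative solution of

$$D_A\eta_A''=\eta_A^m\eta_B^n,\qquad D_B\eta_B(z)-D_A\eta_A(z)=z,\qquad\eta_A(+\infty)=\eta_B(-\infty)=0.\tag{3}$$

Given a possibly random $x_t\in\mathbf R$, we say that *the front converges around $x_t$* if, for all $f\in C_c(\mathbf R^d)$ and $g\in C_c(\mathbf R^{d+1})$, in probability as $t\to\infty$,

$$\begin{aligned}\frac1{m\rho w^d}\sum_xA_t(x)f\Big(\frac{x-x_te_1}w\Big)&\to\int f(y)\,\eta_A(y_1)\,dy,\\ \frac1{n\rho w^d}\sum_xB_t(x)f\Big(\frac{x-x_te_1}w\Big)&\to\int f(y)\,\eta_B(y_1)\,dy,\\ \frac1{\rho w^d}\sum_{\text{reactions }(x,s)}g\Big(\frac{x-x_te_1}w,\frac{s-t}{w^2}\Big)&\to\iint g(y,s)\,(\eta_A^m\eta_B^n)(y_1)\,dy\,ds.\end{aligned}\tag{4}$$

**Theorem 1.** *Let $d>d_c$. Then the front converges around $x_t=\xi\sqrt t$. The limits (4) also hold in $L^p$ for every $p<\infty$.*

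**Theorem 2.** *In the critical case there is a random $x_t$, determined by the process up to time $t$, around which the front converges. In law,*

$$\frac{x_t-\xi\sqrt t}{t^{1/4}(\log t)^{1/2}}\longrightarrow\mathcal N\Big(0,\ \frac{3D_AD_B}{4\pi j(\sqrt{D_A}+\sqrt{D_B})^2}\Big).$$

**Remark 3.** Together the theorems cover every reaction with $m+n\ge3$ in every dimension. For $m=n$ and $D_A=D_B$, equation (3) is, up to scaling, the equation for the function $\eta$ of [1]. So the front found there is the front of the particle system, even for $d=1$. We do not treat $A+B$ for $d\le2$, nor the small minority density on the diffusive scale, which is also studied in [1].

**Remark 4.** Theorem 2 shows that the threshold in Theorem 1 is sharp. Its limits do not depend on $\lambda$, and the front wanders over a distance larger than its width by a factor of order $(\log t)^{1/4}$. Gaussian wandering of this kind was predicted for $A+B$ in [2].

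Section 2 explains the strategy, and Section 3 introduces the scales and profiles. Section 4 treats the reaction term and Section 5 the conserved field. The theorems are proved in Section 6. The Appendix contains two deterministic proofs.

## 2 Strategy of the Proof

A cube of side $w$ in the front contains about $N=\rho w^d$ particles, and $N\to\infty$ under the hypotheses of both theorems. The reaction cancels in the equation

$$\partial_t(a-b)=\Delta(D_Aa-D_Bb)+\text{noise}.$$

This is a Stefan problem, perturbed by the noise and by the overlap $\min(a,b)$.

Overlap forces reactions, and the number of reactions is limited by the supply of particles. In units where $w=\rho=1$, this bounds the overlap in a cylinder of radius $L$ by $L^{-1/k}$ in mean square, up to a negative power of $N$. The argument uses neither local equilibrium nor monotonicity.

The bound is summable over geometric scales. An iteration in the style of De Giorgi and Caffarelli [5] therefore carries the approximation by a translated Stefan solution from the diffusive scale down to the reactive scale.

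The law of mass action is needed only on the reactive scale, for bounded times. It shows that every limit is an entire solution of (2), and a Liouville theorem identifies this solution. In the critical case we then identify the accumulated translation with a martingale.

## 3 The Two Length Scales

### 3.1 Units and construction

From now on $t$ is a large parameter, and either $d>d_c$ or we are in the critical case. We measure lengths, times and densities in units of $w$, $w^2$ and $\rho$. Put

$$h=1/w,\qquad N=\rho w^d,\qquad\ell=N^{-1/(d+1)},\qquad L_0=\sqrt t/w=j/\rho .$$

The particles live on $h\mathbf Z^d$ and are observed at time $L_0^2$. We have $N\asymp t^{\gamma(d(k-1)-2)/2}$ if $d>d_c$, and $N=\kappa_t^{-1/2}$ in the critical case. In both cases $\log t\le CN^2$ and $h/\ell=(j/\sqrt t)^{1/(d+1)}$. We can therefore fix $c_0>0$ so small that $\varepsilon=N^{-c_0}$ satisfies

$$\varepsilon^{-2k}\big(\ell^{1/2}+h/\ell+\rho\log t\big)\to0.\tag{5}$$

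Constants $c,C$ do not depend on $t$. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-p})$ for every $p$. Such bounds will be uniform in the deterministic parameters, so we may intersect $N^C$ of these events.

Give each particle a *free path*, which continues after its death. A *tuple* is a set of $m$ particles of type $A$ and $n$ of type $B$. Each tuple has an independent Poisson clock of rate $\lambda w^2$. A ring at which all its free paths are at the same site is a *mark*. The tuple reacts at a mark if all its members are alive.

This rule determines the process. Indeed, the free paths form a Poisson process, and over a short enough deterministic time interval the clusters of their ranges are dominated by a subcritical branching process.

We use the local central limit theorem and the following standard bound. For any $p$, the probability that a walk moves by $x$ in time $s$ is at most $C_ph^dr^{-d}e^{-p|x|/r}$, where $r^2=s+h^2$.

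Let $a_s$ and $b_s$ be the empirical measures of the living particles, with masses $1/(mN)$ and $1/(nN)$. We also write $a$ for the space-time measure $a_s(dx)ds$. The measure $R$ puts mass $1/N$ at each reaction. A superscript $\ell$ denotes spatial convolution with $\chi_\ell=\ell^{-d}\chi(\cdot/\ell)$, where $\chi$ is a smooth even probability density supported in the unit ball.

The number of free paths that meet the ball $B_r=B_r(0)$, $r\ge L_0$, before time $3L_0^2$ is Poisson with mean at most $CNL_0r^d$. Hence, w.o.p.,

$$\sup_{s\le3L_0^2}(a_s+b_s)(B_r)+R(B_r\times[0,3L_0^2])\le CL_0r^d\quad\text{for all }r\ge L_0.\tag{6}$$

A *cylinder* of radius $L$ is a set $Q=B_L(x)\times(s-L^2,s+L^2)$, and $\sigma Q$ is the concentric cylinder of radius $\sigma L$. We write $\|f\|_Q^2=|Q|^{-1}\int_Qf^2$.

### 3.2 Equation on the diffusive scale

Define

$$a^*=\frac{L_0}{D_A}\Big(\int_{x_1/\sqrt s}^\xi e^{(\xi^2-r^2)/4D_A}dr\Big)_+,\qquad b^*=\frac{L_0}{D_B}\Big(\int^{x_1/\sqrt s}_\xi e^{(\xi^2-r^2)/4D_B}dr\Big)_+ .$$

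At $s=0$ these functions are the mean initial densities. The functions $W^*=a^*-b^*$ and $U^*=D_Aa^*-D_Bb^*$ solve the Stefan problem

$$\partial_sW^*=\Delta U^*,\qquad W^*=\Phi(U^*),\qquad\Phi(U)=U_+/D_A-U_-/D_B .$$

Moreover $U^*/L_0$ is a $C^{1,1}$ function of $x_1/\sqrt s$ that vanishes at $\xi$ with slope $-1$. A subscript $X$ denotes translation by $Xe_1$.

Put $z=x_1-\xi\sqrt s$. For $0\le s'\le s$ and $q=|x-y|+\sqrt{s-s'}$ we have

$$a^*(y,s')\le Ca^*(x,s)+CL_0\min(1,q/\sqrt s)\,(q/|z|)^{1/4},\tag{7}$$

and likewise for $b^*$. This follows from $a^*\asymp L_0\min(1,z_-/\sqrt s)$: the first term suffices if $q\le c|z|$, and the second otherwise.

A *reference point* is a point $P=(x^0,s^0)=(\xi L_0e_1+x',L_0^2+s')$, with $x'\perp e_1$ and $s'$ independent of $t$. Given $P$, let $Q_L(X)$ be the cylinder of radius $L$ centered at $(x^0+Xe_1,s^0)$. We only use $1\le L\le\delta_0L_0$, where $\delta_0\le1/10$ is a small constant. In $Q_L(X)$ we have $|\partial_1U^*_X+1|\le C\delta_0$, and $U_X^*$ vanishes within $C\delta_0L$ of the central hyperplane. The constants below do not depend on $P$, provided $t$ is large.

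### 3.3 Equation on the reactive scale

In our units (2) reads

$$\partial_sa-D_A\Delta a=\partial_sb-D_B\Delta b=-a^mb^n.\tag{8}$$

The following proposition is proved in the Appendix.

**Proposition 5.** *Problem (3) has at most one nonnegative solution. Let $(a,b)$ be a nonnegative classical solution of (8) on $\mathbf R^d\times\mathbf R$ such that*

$$\|a-(x_1)_-/D_A\|_Q+\|b-(x_1)_+/D_B\|_Q\le CL^{-1/k}\tag{9}$$

*for all cylinders $Q$ of radius $L\ge1$ centered on $\{x_1=0\}$. Then $(a,b)$ depends only on $x_1$ and solves (3).*

Existence for (3) will follow from Section 6.1.

## 4 The Reaction Term

### 4.1 Marks

Let $S(T)$ be the probability that a tuple started at one site has no mark during a time $T$, measured in the original units. By the Markov property, the probability that a given tuple has its last mark of $(s,s+\tau]$ at the site $x$ and at a time in $ds'$ is

$$\lambda w^2\,S\big((s+\tau-s')w^2\big)\,\mathbf P(\text{all members are at }x\text{ at time }s')\,ds'.\tag{10}$$

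**Lemma 6.** *The function $\tau\mapsto c_{mn}\lambda S(\tau w^2)/\kappa_t$ tends to $1$ in $L^1(0,1)$, and $S(T)\ge c\kappa_t$ for $T\le t$.*

*Proof.* We follow Dvoretzky and Erdős [10]. By (10),
$$1-S(T)=\lambda\int_0^TG'(s)S(T-s)\,ds.$$
If $d>d_c$, then $G(\infty)<\infty$, and so $S(\infty)=1/(1+\lambda G(\infty))$.

In the critical case $G'(s)\sim(4\pi s)^{-1}(D_1D_2+D_1D_3+D_2D_3)^{-1/2}$. Since $S$ decreases, $S(T)(1+\lambda G(T))\le1$. With $T'=T\log T$ we also have
$$1-S(T')\le\lambda S(T)G(T')+\lambda\big(G(T')-G(T'-T)\big).$$
Thus $\lambda S(T)G(T)\to1$. The claims follow, because $c_{mn}=2$ and $\log w^2\sim\frac12\log t$. ∎

In the next lemma the sums run over tuples that are marked in an interval $J$. The place of the first mark of $I$ in $J$ is $y_I$, and $I\sim I'$ means that $I\ne I'$ share a particle.

**Lemma 7.** *Let $J=(s,s+\tau]$ with $\ell^2/2\le\tau\le1$, let $K\ge1$ and $\vartheta\in\{0,1\}$. Consider free paths started from deterministic sites before time $s$. Suppose that during $[s,s+3\tau]$ their expected number at any site $y$ is at most $K\rho e^{\vartheta|y|}$. Then*

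$$\mathbf E\sum_Ie^{-2k|y_I|}\le CK^kN\tau,\tag{11}$$

$$\mathbf E\sum_{I\sim I'}e^{-3k\vartheta|y_I|}\le CK^{k-1}\big(\tau+N^{-1}+\rho\log t\big)\,\mathbf E\sum_Ie^{-2k\vartheta|y_I|}.\tag{12}$$

*Proof.* Consider the time $\tau$ following a mark. The expected part of it that the tuple spends together, within distance one of the mark, is at least
$$c\int_0^\tau(1+w^2s')^{-d(k-1)/2}ds'\ge\frac c{\kappa_tw^2}.$$
Let $f(x)=e^{-p|x|}$ with $0\le p\le3k$, let $s_1\in[s,s+\tau]$, and let $y$ be the place of the first mark in $(s_1,s+\tau]$. The strong Markov property gives

$$\mathbf E[f(y);\text{ there is such a mark}]\le C\kappa_tw^2\int_{s_1}^{s_1+2\tau}\sum_xf(x)\,\mathbf P(\text{all at }x\text{ at time }s')\,ds'.\tag{13}$$

Summing over tuples gives (11), since $\kappa_tw^{d+2}\rho^k=N$.

For (12), call $I_1$ the tuple of the pair that is marked first, say at $(y_1,s_1)$, and $I_2$ the other. Condition on the paths and the clock of $I_1$ up to time $s_1$. Apply (13) to $I_2$ and sum over $I_2$.

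If $i$ particles are shared, they start from $y_1$, and the other $k-i$ are independent of the conditioning. We bound the kernels of all but one of the shared particles by their suprema. The conditional expectation of $\sum_{I_2}f(y_{I_2})$ is then at most

$$Cf(y_1)e^{k\vartheta|y_1|}K^{k-1}\sum_{i=1}^{k-1}\kappa_tw^2\rho^{k-i}\int_0^{2\tau}(1+w^2s')^{-d(i-1)/2}ds'.$$

The term $i=1$ equals $2\tau$. If $d=1$, the term $i=2$ is $O(\kappa_t\rho^{k-2}w)=O(1/N)$. All other terms are $O(\rho\log t)$. Use $p=0$ if $I=I_1$, and $p=3k\vartheta$ if $I=I_2$. ∎

### 4.2 Overlap forces reactions

Put $\mu_r(x,s)=r^{-d}\min\{a_s(B_r(x)),b_s(B_r(x))\}$. We use two choices of a radius $r$ and a function $\mathcal G$:

- (i) $r=\ell$ and $\mathcal G(\mu)=\min\{(\mu-k\ell)_+^k,\ \varepsilon^{-2}\mu\}$;
- (ii) in the critical case, $\log t\le r\le L_0$ and $\mathcal G(\mu)=(\mu-1/r)_+/(r^2\log t)$.

The second is needed only in Section 6.2.

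**Lemma 8.** *Let $f:\mathbf R^d\times[0,2L_0^2]\to[0,1]$ be deterministic. Let $f^+(x,s)$ be the supremum of $f(x',s')$ over $|x'-x|\le r/\ell$, $|s'-s|\le r^2$. In both cases, w.o.p.,*

$$\iint f\,\mathcal G(\mu_r)\le C\int f^+dR+1.$$

*Proof.* Condition on the past at time $s$. The ball $B_r(x)$ contains at least $p=\lceil Nr^d\mu_r\rceil$ living particles of each type. By (10) and Lemma 6, a tuple formed from them is marked in $(s+r^2/2,s+r^2]$ with probability at least
$$c\kappa_t(rw)^{2-d(k-1)}=c\ell^{k+1}.$$

We may assume $p\ge k$, since otherwise $\mathcal G(\mu_r)=0$. In case (i), form $\lfloor p/q\rfloor$ disjoint groups, each with $q=\min(p,\lfloor\varepsilon^{-2}/\ell\rfloor)$ particles of each type. Let $Y$ be the number of tuples of one group that are marked in the above interval.

Lemma 7 applies to a group with $\vartheta=0$ and $K=C\varepsilon^{-2}$, and disjoint tuples are independent. By (5), therefore, $\mathbf EY^2\le C\mathbf EY+(\mathbf EY)^2$. Since $q^k\ell^{k+1}\le1$, the second moment inequality gives $\mathbf P(Y\ge1)\ge cq^k\ell^{k+1}$. In case (ii), take as groups $\lfloor p/k\rfloor$ disjoint tuples.

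Call a group *successful* if $Y\ge1$ and none of its free paths moves more than $r/2\ell$ during $(s,s+r^2]$. The second condition fails with probability at most $N^Ce^{-c/\ell}$, which is negligible. In both cases the conditional expectation of the number of successes is thus at least $cNr^{d+2}\mathcal G(\mu_r(x,s))$.

A successful group loses a member during $(s,s+r^2]$, at the latest at its mark, and this happens within distance $r/\ell$ of $x$. One reaction accounts for at most $k$ groups.

Now let $(x,s)$ run over a translate of the grid $3r\mathbf Z^d\times r^2\mathbf Z$. The groups formed at one time are conditionally independent. A Bernoulli variable $\beta$ satisfies $\mathbf Ee^{-f\beta}\le e^{-f\mathbf E\beta/2}$ for $0\le f\le1$. Successive conditioning gives

$$\mathbf E\exp\Big(cNr^{d+2}\sum_{\rm grid}f\,\mathcal G(\mu_r)-kN\int f^+dR\Big)\le1 .$$

Average over the translates with Jensen's inequality, and apply Markov's inequality. The exceptional probability is at most $e^{-cN}$. ∎

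### 4.3 The law of mass action

**Proposition 9.** *Let $s_1=s_1(t)$ be deterministic, let $T\in[s_1-2,s_1-1]$ be a stopping time, and let the point $\hat x$ be known at time $T$. Assume that $\langle a_T+b_T,e^{-|\cdot-\hat x|}\rangle\le C$ with probability tending to one. Move the origin to $(\hat x,s_1)$.*

*Then the measures $a,b,R$ on $\{s>0\}$, together with $a_s,b_s$ for rational $s>0$, are tight in the vague topology. Every limit in law is almost surely given by a nonnegative classical solution of (8), with $R=a^mb^n$.*

*Proof.* Condition on the past at time $T$, on the stated event. On every bounded interval of positive times, the free paths of the particles alive at $T$ satisfy the hypothesis of Lemma 7 with $\vartheta=1$ and $K=O(1)$. Their empirical measures dominate $a_s,b_s$ and have variance $O(1/N)$.

With (11), this gives tightness. It also shows that in the limit $a_s,b_s\le Ce^{|x|}dx$ and that $R$ charges no fixed time. For rational $s<s'$ the limit satisfies

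$$a_{s'}=e^{(s'-s)D_A\Delta}a_s-\int_s^{s'}e^{(s'-r)D_A\Delta}R(\cdot,dr),\tag{14}$$

and likewise for $b$. Indeed, the lattice version of (14), tested against a smooth function of compact support, holds up to a martingale of variance $O(1/N)$, and (11) controls the spatial tails. The version integrated over $s'$ identifies the space-time measure $a$ in the same way.

Fix a smooth $f\ge0$ of compact support and a rational interval $J=(s,s+\tau]$, $\tau<1$. Let $Y_1=N^{-1}\sum_If(y_I)$, summed over the tuples that are alive at time $s$ and marked in $J$. Such a tuple either reacts at its first mark in $J$, or has already lost a member to another tuple marked in $J$. We apply (11) and (12) to the larger family of particles alive at $T$, and get

$$\mathbf E|R(f1_J)-Y_1|\le C\tau^2+o(1),\qquad\mathbf E\operatorname{Var}(Y_1\mid\mathcal F_s)\le C/N,$$

where $\mathcal F_s$ is the past at time $s$. The second bound uses the conditional independence of disjoint tuples.

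Define $Y_2$ like $Y_1$, but evaluate $f$ at the last mark in $J$, and keep only the tuples for which this mark comes after $s+\tau^2$. Given a first mark at $y$, the expected change of $f$ is at most $C\sqrt\tau e^{-2k|y|}$. Hence (11), applied to $J$ and to $(s,s+\tau^2]$, gives $\mathbf E|Y_1-Y_2|\le C\tau^{3/2}$.

We compute $\mathbf E(Y_2\mid\mathcal F_s)$ from (10). The sum over tuples is a product of two elementary symmetric polynomials in the transition probabilities. Each of these probabilities is at most $C_\tau h^d=C_\tau\rho/N$, so allowing repeated particles causes a vanishing error. The local central limit theorem and Lemma 6 give, in probability,

$$\mathbf E(Y_2\mid\mathcal F_s)-\int_{s+\tau^2}^{s+\tau}\!\!\int f\,\big(e^{(s'-s)D_A\Delta}a_s\big)^m\big(e^{(s'-s)D_B\Delta}b_s\big)^n\,dx\,ds'\to0 .$$

By Fatou's lemma, in the limit $R(f1_J)$ differs from this integral by $O(\tau^{3/2})$ in mean. Sum over a partition into intervals of length $\tau$ and let $\tau\to0$. This shows first that $R\le Ce^{k|x|}dx\,ds$ on bounded time intervals. Then $a$ and $b$ are continuous by (14), and the same limit gives $R=a^mb^n$. Parabolic regularity completes the proof. ∎

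## 5 The Equation for $a-b$

### 5.1 The noise $Z$

Let $\Omega=\mathbf R^d\times[0,2L_0^2]$. For a deterministic set $E\subset\Omega$ put

$$\Xi_A^E=\frac1{mN}\sum\big(\delta_{(y',s)}-\delta_{(y,s)}\big)-D_A\Delta(1_Ea).$$

The sum runs over the jumps $y\to y'$ of living $A$ particles with $(y,s)\in E$, and $\Delta$ is the Laplacian of $\mathbf R^d$. By construction, $(\partial_s-D_A\Delta)a=-R+\Xi_A^\Omega$ in the interior of $\Omega$.

Let $Z_A^E$ be the Duhamel solution of $(\partial_s-D_A\Delta)Z=(\Xi^E_A)^\ell$. Its initial value is $a_0^\ell-a^*(\cdot,0)$ if $E$ contains $\{s=0\}$, and $0$ if $E$ is disjoint from $\{s=0\}$. No other sets will occur. The field $Z_B^E$ is defined in the same way. We also put

$$\varphi(x)=e^{-|x|/2L_0},\qquad\|f\|_*^2=L_0^{-d-2}\int_\Omega\varphi^2f^2 .$$

**Lemma 10.** *Let $Q=Q_L(X)$ be deterministic. Each of the following statements holds w.o.p., and so does its analogue for $B$.*

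(a) *If $\|(a^\ell-2a_X^*)_+\|_{6Q}\le1$, then $|Z_A^{5Q}|\le\varepsilon a_X^*+\nu$ on $5Q$, where $\|\nu\|_{5Q}\le\varepsilon$.*

(b) *$|Z_A^\Omega|\le\varepsilon a^*+\nu$, where $\|\nu\|_*\le\varepsilon\big(1+\|(a^\ell-2a^*)_+\|_*\big)$.*

(c) *If $E\cap5Q=\emptyset$, then $\|Z_A^E\|_{4Q}\le\varepsilon\big(1+\sum_{i\ge0}(2^iL)^{-d-3}a(E\cap2^iQ)\big)$.*

*Proof.* Let $r_s=(s+\ell^2)^{1/2}$ and

$$\mathcal K(y,s)=\ell\,r_s^{-d-3}e^{-|y|/r_s}1_{s>0},\qquad H=\mathcal K*(1_Ea).$$

The kernel $\mathcal K$ has mass $O(1)$. Convolution with it is bounded in $L^2$ and in $\|\cdot\|_*$.

Leave aside the initial value, and fix $(x,s)$. The derivatives of order $i$ of $e^{sD_A\Delta}\chi_\ell$ are at most $Cr_s^{-d-i}e^{-|y|/r_s}$. Compensating the jumps writes $Z_A^E(x,s)$ as the final value $M$ of a martingale plus a drift.

The drift comes from the difference between the discrete and continuous Laplacians, and is at most $C(h/\ell)^2H$. Since $N^{-1}=\ell^{d+1}$, the martingale has jumps at most $Ch$ and bracket $\langle M\rangle\le C\ell H$. Therefore $\mathbf E\exp(\pm\ell^{-1/2}M-\ell^{-1}\langle M\rangle)\le1$, and by (5),

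$$|Z_A^E|\le\varepsilon^2(H+\zeta),\qquad\text{where }\zeta\ge0,\quad\mathbf P(\zeta(x,s)>v)\le2e^{-v}.$$

By Jensen's and Markov's inequalities, any one of our norms of $\zeta$ is at most $\varepsilon^{-1/2}$ w.o.p.

The centered Poisson initial value is treated by the same exponential bound. It adds a second such variable to $\zeta$, and it adds to $H$ the term
$$H_0=C\ell r_s^{-d-1}\int e^{-|x-y|/r_s}a^*(y,0)\,dy.$$
By Poisson summation, the mean of the initial value is at most $CL_01_{|x_1|\le2\ell}+\ell$ in absolute value. Its heat evolution is thus bounded by
$$H_1=\ell+C\ell L_0r_s^{-1}e^{-|x_1|/r_s}.$$

For (a), note that $H\le C\mathcal K*(1_{6Q}a^\ell)$. With $q$ as in (7), the integral of $\mathcal Kq^{5/4}$ over time differences up to $CL^2$ is $O(\ell L^{1/4})$. So (7) gives

$$H\le Ca_X^*+C\ell\,(L/|z-X|)^{1/4}+C\mathcal K*\big(1_{6Q}(a^\ell-2a^*_X)_+\big).$$

The last two terms have norm $O(1)$, which proves (a).

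For (b), the same computation gives

$$H+H_0\le Ca^*+C\ell L_0r_s^{-3/4}|z|^{-1/4}+C\mathcal K*\big(1_\Omega(a^\ell-2a^*)_+\big).$$

The middle term and $H_1$ have $\|\cdot\|_*$-norm $O(\ell)$.

For (c), use $\mathcal K(y,s)\le C\ell(|y|+\sqrt s)^{-d-3}$, and $H_0+H_1\le C\ell$ on $4Q$. ∎

### 5.2 The overlap

Given $E$ and $X$, we remove the noise by setting $\bar a=a^\ell-Z_A^E$ and $\bar b=b^\ell-Z_B^E$. Then

$$(\partial_s-D_A\Delta)\bar a=(\partial_s-D_B\Delta)\bar b=-R^\ell.\tag{15}$$

This holds in $\Omega$ if $E=\Omega$, and in $4Q$ if $E=5Q$. Put

$$u=D_A\bar a-D_B\bar b-U_X^*,\qquad\omega=\bar a-\bar b-W_X^*,\qquad\bar\mu=\min(\bar a,\bar b),$$

$$\mathrm{dev}=|\bar a-a^*_X|+|\bar b-b^*_X|,\qquad g=(a^\ell-2a_X^*)_++(b^\ell-2b_X^*)_+ .$$

The numbers $\bar a-\bar\mu$ and $\bar b-\bar\mu$ are nonnegative, and one of them vanishes. Hence

$$\partial_s\omega=\Delta u,\qquad\omega=u/\mathcal D+e,\qquad|e|\le C|\bar\mu|,\qquad\mathrm{dev}\le C(|u|+|\bar\mu|).\tag{16}$$

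Here $1/\mathcal D=\int_0^1\Phi'(U_X^*+\theta u)\,d\theta$, so $\mathcal D$ lies between $D_A$ and $D_B$.

Suppose that $\bar a,\bar b\le CL$, that $|Z_A^E|\le\varepsilon a_X^*+\nu$, and that $|Z_B^E|\le\varepsilon b_X^*+\nu$. With $\nu'=\nu+\varepsilon\,\mathrm{dev}$ we have $|Z_A^E|\le\varepsilon|\bar a|+\nu'$. Thus $-2\nu'\le\bar a\le2a^\ell+2\nu'$, and likewise for $\bar b$. It follows that $|\bar\mu|\le C\min(\mu_\ell,L)+2\nu'$. With $\mathcal G=\mathcal G(\mu_\ell)$ as in case (i) of Section 4.2, this gives

$$\bar\mu^2\le C\big(\ell^2+\mathcal G^{2/k}+\varepsilon^2L\,\mathcal G+\nu^2+\varepsilon^2\mathrm{dev}^2\big).\tag{17}$$

We write $\Lambda(L)=L^{-1/k}+\varepsilon$.

**Lemma 11.** *For $E=\Omega$ and $X=0$ we have $\|\mathrm{dev}\|_*+\|g\|_*\le C\Lambda(L_0)$ w.o.p.*

*Proof.* All the norms below are almost surely finite, by domination by the free paths. The fields $\bar a,\bar b$ have the same initial values as $a^*,b^*$, so (15) gives $\bar a,\bar b\le CL_0$. Lemma 8 with $f=\varphi^2$, together with (6), gives $\int_\Omega\varphi^2\mathcal G\le CL_0^{d+1}$. By (17) and Jensen's inequality,

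$$\|\bar\mu\|_*\le C\big(\Lambda(L_0)+\|\nu\|_*+\varepsilon\|\mathrm{dev}\|_*\big).$$

Next we use a form of the duality estimate of Pierre and Schmitt [16]. The function $v=\int_0^su$ satisfies $\Delta v=\omega$. By (16),

$$\frac12\frac d{ds}\int\varphi^2|\nabla v|^2=-\int\varphi^2u\omega-2\int\varphi u\nabla\varphi\cdot\nabla v\le\int\varphi^2\big(-cu^2+C\bar\mu^2+CL_0^{-2}|\nabla v|^2\big).$$

Gronwall's lemma gives $\|u\|_*\le C\|\bar\mu\|_*$, and hence $\|\mathrm{dev}\|_*\le C\|\bar\mu\|_*$. Finally $g\le\mathrm{dev}+2\nu$, and $\|\nu\|_*\le C\varepsilon(1+\|g\|_*)$ by Lemma 10(b). Combining these bounds and absorbing the small terms proves the lemma. ∎

### 5.3 From the diffusive to the reactive scale

In a cylinder $Q$, let $\mathcal D^0$ equal $D_A$ on the half with smaller $x_1$ and $D_B$ on the other half. The following lemma is proved in the Appendix.

**Lemma 12.** *For every $\theta>0$ there are $\sigma\in(0,1/2)$, $\delta>0$ and $C_\theta$ with the following property. Let $u,e\in L^2(Q)$ satisfy $\partial_s(u/\mathcal D+e)=\Delta u$, where $\mathcal D$ is measurable, lies between $D_A$ and $D_B$, and $|\{\mathcal D\ne\mathcal D^0\}|\le\delta|Q|$. Then the mean $y$ of $u$ over $\sigma Q$ satisfies*

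$$\|u-y\|_{\sigma Q}\le\theta\|u\|_Q+C_\theta\|e\|_Q .$$

**Proposition 13.** *There are constants $\sigma,\delta_0,L_*$ such that the following holds w.o.p. for each reference point. Put $L_i=(\sigma/7)^{i-1}\delta_0L_0$ for $i\ge1$. There are $X_1=0,X_2,\ldots\in\ell\mathbf Z$ such that, for $L_i\ge L_*$ and $Q_i=Q_{L_i}(X_i)$,*

$$|X_{i+1}-X_i|+\|\mathrm{dev}_i\|_{Q_i}+\|\nu_i\|_{Q_i}\le C\Lambda(L_i),\qquad R(2Q_i)\le CL_i^{d+1},\tag{18}$$

$$|a^\ell-a^*_{X_i}|\le\varepsilon a^*_{X_i}+\mathrm{dev}_i+\nu_i,\qquad|b^\ell-b^*_{X_i}|\le\varepsilon b^*_{X_i}+\mathrm{dev}_i+\nu_i\quad\text{in }Q_i.\tag{19}$$

*The index $i$ refers to the choice $E=5Q_i$, $X=X_i$.*

*Proof.* There are at most $N^C$ cylinders $Q_{L_i}(X)$ with $X\in\ell\mathbf Z$ and $|X|\le(\log t)^2$. We work on the event where (6) and Lemmas 8, 10 and 11 hold for all of them, with $E$ in Lemma 10(c) of the form $\Omega\setminus5Q$ or $5Q'\setminus5Q$. The rest of the argument is deterministic.

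We prove by induction that, for a constant $K$,

$$\|g_i\|_{6Q_i}\le1,\qquad\|u_i\|_{Q_i}\le K\Lambda(L_i).\tag{20}$$

The constants are chosen in the order $\theta$ (which fixes $\sigma$ and $\delta$), $\delta_0$, $K$, $L_*$, and then $t$ is taken large. For $i=1$, (20) follows from Lemma 11, Lemma 10(c) and (6), provided $K\ge C(\delta_0)$.

Assume (20) for some $i$ with $L_i\ge L_*$, and drop the index.

*The overlap is small.* Lemma 10(a) gives (19) with $\|\nu\|_{5Q}\le2\varepsilon$. It also gives $\|\bar a\|_{4Q}+\|\bar b\|_{4Q}\le CL$. By (15) and the mean value inequality for subsolutions, $\bar a,\bar b\le CL$ in $3Q$. Testing (15) with a cutoff function gives $R(2Q)\le CL^{d+1}$.

By Lemma 8, the mean of $\mathcal G$ over $Q$ is then at most $C/L$. Now (16) and (17) give, for large $t$,

$$\|\bar\mu\|_Q\le C\Lambda(L),\qquad\|\mathrm{dev}\|_Q\le CK\Lambda(L),$$

with $C$ independent of $K$.

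*The new center.* We have $\mathcal D=\mathcal D^0$ wherever the distance to the central hyperplane exceeds $C\delta_0L+2|u|$. By Chebyshev's inequality, the remaining set has relative measure at most
$$C\delta_0+C(\|u\|_Q/L)^{2/3}\le\delta.$$
So Lemma 12 applies, and $|y|\le C_\theta K\Lambda(L)$. Choose $X_{i+1}\in\ell\mathbf Z$ within $\ell$ of $X_i+y$. Then $6Q_{i+1}\subset\sigma Q$, and in this set

$$|U^*_{X_{i+1}}-U^*_{X_i}-y|\le C\delta_0|y|+C\ell .$$

The steps add up to $O(\log t)$, so the centers remain in the allowed range.

*The next scale.* Replacing $Z^{5Q_i}$ by $Z^{5Q_{i+1}}$ changes the fields on $Q_{i+1}$ by at most $C_\theta\varepsilon$ in norm. This follows from Lemma 10(c), since $(a+b)(5Q)\le CL^{d+3}$. Altogether,

$$\|u_{i+1}\|_{Q_{i+1}}\le\big((C\theta+C_\theta\delta_0)K+C_\theta\big)\Lambda(L_i)\le K\Lambda(L_{i+1}).$$

By (19) we also have $g_{i+1}\le C(\mathrm{dev}_i+\nu_i+|y|+\ell)$ in $6Q_{i+1}$. Thus $\|g_{i+1}\|_{6Q_{i+1}}\le C_\theta K\Lambda(L_i)$, which is at most $1$ if $L_*$ is large. ∎

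Let $Q^-$ denote the earlier half of a cylinder $Q$.

**Corollary 14.** *For each reference point $P$ there is a random variable $X=X(P)$, known at time $s^0$, such that w.o.p. $|X|\le C\log t$ and*

$$\|a^\ell-a^*_X\|_{Q_L^-(X)}+\|b^\ell-b^*_X\|_{Q_L^-(X)}\le C(L^{-1/k}+\varepsilon L)\quad\text{for }1\le L\le\delta_0L_0/2.\tag{21}$$

*Moreover, w.o.p., $X(P)-X(P')=o(1)$ and $|X-X_i|\le C(1+\varepsilon\log L_i)$. If $d>d_c$, then $X=o(1)$ w.o.p.*

*Proof.* Choose $i_0$ with $L_{i_0}\asymp1/\varepsilon$. Summing (18) gives $|X_i-X_{i_0}|\le CL_i^{-1/k}$ for $i\ge i_0$, and $|X_i-X_{i_0}|\le C(1+\varepsilon\log L_i)\le C\varepsilon L_i$ for $i\le i_0$. So $X_{i_0}$ satisfies (21), by (19). Also $|X_{i_0}|\le C(\varepsilon^{1/k}+\varepsilon\log t)$, which tends to zero if $d>d_c$.

Let $X(P)$ be the least $X\in\ell\mathbf Z$ with $|X|\le C\log t$ that satisfies (21), and $0$ if there is none. It is known at time $s^0$.

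Suppose that $X$ and $X'$ in this range satisfy (21) for $P$ and $P'$. Compare $U_X^*$ and $U_{X'}^*$ on the intersection of the two half cylinders of radius $L=10|X-X'|+\varepsilon^{-1/2}$. This gives $|X-X'|\le C(L^{-1/k}+\varepsilon L)$, and hence $|X-X'|\le C\varepsilon^{1/2k}$. In particular $X(P)-X_{i_0}=o(1)$. ∎

## 6 Proof of the main results

### 6.1 The shape of the front

Let $P_0=(\xi L_0e_1,L_0^2)$, $X=X(P_0)$ and $x_t=\xi\sqrt t+wX$. Fix an integer $M\ge1$ and put $s_1=L_0^2-M$. Let $P'$ and $P''$ be the reference points at $\xi L_0e_1$ with times $s_1-2$ and $s_1-1$. Put

$$\hat x=(\xi L_0+X(P'))e_1,\qquad Y(s)=\langle a_s+b_s,e^{-|\cdot-\hat x|}\rangle .$$

By (21) at $P''$ and by (6), the integral of $Y$ over $[s_1-2,s_1-1]$ is at most a constant $C$ w.o.p. Let $T$ be the first time in this interval at which $Y<2C$, and $T=s_1-1$ if there is none. Then Proposition 9 applies.

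We have $X(P')-X\to0$, and $M$ is arbitrary. So the system seen from $((\xi L_0+X)e_1,L_0^2)$ is tight. By a diagonal argument, every limit is an entire solution of (8) with $R=a^mb^n$.

In these coordinates $a_X^*\to(x_1)_-/D_A$ and $b^*_X\to(x_1)_+/D_B$ locally uniformly. The $L^2$ norm is lower semicontinuous under vague convergence. Hence (21), used for all reference points with rational $x',s'$, gives (9) for the limit.

By Proposition 5 the limit is $(\eta_A,\eta_B)$, and in particular (3) has a solution. The limit is deterministic, so the front converges around $x_t$. This proves the first part of Theorem 2.

If $d>d_c$, then $X\to0$, and $x_t$ can be replaced by $\xi\sqrt t$. It remains to bound the moments of the left sides of (4). Each is at most $C/N$ times the number of particles alive at $T$ whose free paths visit a fixed compact set, for $M$ large enough.

On $\{Y(T)\le2C,\ |X(P')|\le1\}$ this number is conditionally a sum of independent Bernoulli variables with total mean $O(N)$. The complementary event has probability $O(t^{-p})$ for all $p$, and the unconditional moments grow at most polynomially in $t$. So all moments are bounded, and Theorem 1 follows. ∎

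### 6.2 The position of the front

We now consider the critical case, so that $N^2\asymp\log t$. Put

$$A=\pi^{-1/2}(\sqrt{D_A}+\sqrt{D_B})^{-1}.$$

**Proposition 15.** *Let $L=L(t)$ be deterministic, with $\sqrt N\varepsilon^{-3/4}\le L\le(\log t)^3$, and assume that $\mathbf P(|X|\le\varepsilon^{1/2}L)\to1$. Then, in probability,*

$$X=\sqrt{D_AD_B}\,M+O(\varepsilon L+\log\log t),$$

*where $M\sqrt{N/\log t}$ converges in law to $\mathcal N(0,3A^2/4)$.*

This implies Theorem 2. The hypothesis holds for $L=(\log t)^3$. If it holds for $L$, the conclusion shows that it holds for $\max(\varepsilon^{1/4}L,\sqrt N\varepsilon^{-3/4})$. After a bounded number of steps we reach $L=\sqrt N\varepsilon^{-3/4}$, where the error is $o(\sqrt N)$. The stated variance follows from $w^2/N=\sqrt t/j$.

*Proof of Proposition 15.* Recall that $z=x-\xi\sqrt s$. Let $D(z)=D_A$ for $z<0$ and $D(z)=D_B$ for $z>0$, and put

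$$V=a^\ell-b^\ell-W^*,\qquad\Gamma=a^\ell1_{z>0}+b^\ell1_{z<0},\qquad\Xi=\Xi_A^\Omega-\Xi_B^\Omega .$$

Then
$$\partial_sV=\partial_x^2\big(D(z)V+(D_A-D_B)\Gamma\big)+\Xi^\ell.$$

With $\tau=L_0^2+L^2-s$, the function
$$\Psi=A\tau^{-1/2}e^{-z^2/4D(z)\tau}$$
is $C^{1,1}$ in $z$. It satisfies $\Psi_\tau=D(z)\Psi_{zz}$ and $\int\Psi/D(z)\,dz=(D_AD_B)^{-1/2}$.

Let $\theta(s)$ be $1$ on $[L_0^2/2,L_0^2-L^2]$, zero outside $[L_0^2/4,L_0^2]$, and linear in between. Testing the equation with $\psi=\theta\Psi$ gives

$$L^{-2}\int_{L_0^2-L^2}^{L_0^2}\!\int\Psi V=\langle\Xi,\psi^\ell\rangle+(D_A-D_B)\iint\Gamma\psi_{zz}+\iint fV,\tag{22}$$

where $f=\theta'\Psi1_{s<L_0^2/2}-\xi\psi_z/2\sqrt s$.

We split the integrals into shells between the cylinders $Q_r=Q_r(0)$, with $r=2^pL\le cL_0$. The first shell is $Q_L$ itself. On the shell of radius $r$,
$$|\psi_z|\le Cr^{-2},\qquad|\psi_{zz}|\le Cr^{-3},\qquad|f|\le CL_0^{-1}r^{-2}.$$
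Outside the last shell these bounds hold with $r=L_0$ and an additional factor $\varphi^2$. By Lemma 11 and (6), that region contributes $O(1)$ to each of the shell sums below. By the hypothesis and Corollary 14, each $Q_{4r}$ lies in one of the cylinders of Proposition 13, with $L_i\asymp r$.

**The left side.** By (21), (6) and the Gaussian decay of $\Psi$, replacing $V$ by $W_X^*-W^*$ costs $O(1+\varepsilon L)$. At distances of order $L$ from the front, $W_X^*-W^*=X/D(z)+o(1)$, except on the set $|z|\le|X|$, where it is $O(|X|)$. Since $X^2/L\le\varepsilon L$, the left side of (22) equals
$$X/\sqrt{D_AD_B}+O(1+\varepsilon L).$$

**The martingale.** Write $\langle\Xi,\psi^\ell\rangle$ as the final value $M$ of a martingale plus a drift. The drift has mean absolute value at most $C(h/\ell)^2L_0\log t=o(1)$. The jumps of the martingale are $O(h/N)$.

In the bracket, replace the discrete gradient of $\psi^\ell$ by $\psi_z$, and $a,b$ by $z_-/D_A,z_+/D_B$. By (21), this changes $N\langle M\rangle$ by $O((1+|X|)/r+\varepsilon+r/L_0)$ on the shell of radius $r$. The sum of these errors is $o(\log t)$. On each half line $\int|z|\Psi_z^2\,dz=A^2/2\tau$. Therefore, in probability,

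$$N\langle M\rangle=A^2\Big(\frac1m+\frac1n\Big)\int_{L^2}^{L_0^2}\frac{d\tau}\tau+o(\log t)=\Big(\frac{3A^2}4+o(1)\Big)\log t .$$

The martingale central limit theorem gives the stated limit for $M$.

**The term with $\Gamma$.** It is bounded by $C$ plus $C$ times the sum over $r$ of the means of $\Gamma$ over $Q_r$. For $r\le(\log t)^8$, (19) and Corollary 14 bound this mean by $C(1+X^2/r)$. These scales contribute $O(\log\log t+\varepsilon L)$.

For larger $r$, put $r'=r^{1/8}$, $a'=a_s(B_{r'}(x))/r'$ and $b'=b_s(B_{r'}(x))/r'$. Since $|X_i|\le Cr'$, averaging (19) gives a function $g'$ with $\|g'\|_{Q_{2r}}\le Cr'$ such that
$$a'\le g',\qquad b'\ge cz-g'\qquad\text{in }Q_{2r}\cap\{z>0\}.$$
In this set, therefore, $a'\le\mu_{r'}+g'1_{2g'\ge cz}$.

By Chebyshev's and the Cauchy–Schwarz inequalities, the last term has mean at most $Cr'(r'/r)^{1/3}=Cr^{-1/6}$. By case (ii) of Lemma 8 and by (18), the mean of $\mu_{r'}$ is at most $1/r'+Cr'^2\log t/r\le Cr^{-1/8}$.

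The mean of $a^\ell1_{z>0}$ over $Q_r$ is at most $C$ times that of $a'1_{z>0}$ over $Q_{2r}$. The same argument applies to $b$. So the scales $r>(\log t)^8$ contribute $O(1)$.

**The term with $f$.** Write $V=\omega+Z_A^\Omega-Z_B^\Omega$, where $\omega$ belongs to $E=\Omega$ and to the translation $0$. With $L_i\asymp r$ as above and $E_i=\Omega\setminus5Q_i$,

$$|\omega|\le\mathrm{dev}_i+C|X_i|+|Z_A^{E_i}|+|Z_B^{E_i}|\quad\text{in }Q_r.$$

By (18) we have $|X_i|\le Ci$. By (19) and (6), the sum in Lemma 10(c) is also at most $Ci$. Thus $\|\omega\|_{Q_r}\le C\log(L_0/r)$, and
$$\iint|f\omega|\le C+C\sum_r(r/L_0)\log(L_0/r)=O(1).$$

For the noise it suffices to use that the mean densities are at most $CL_0$. The martingale isometry and the energy identity for the heat semigroup give, for $s\ge L_0^2/4$,

$$\mathbf E|\langle Z_A^\Omega(s),f(s)\rangle|\le C(L_0/N)^{1/2}\|f(s)\|_{L^2}+C\big((h/\ell)^2L_0+\ell\big)\|f(s)\|_{L^1},$$

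and likewise for $B$. The second term accounts for the drift and for $H_1$ in the proof of Lemma 10. Since $\int\|f\|_{L^2}ds\le CL_0^{-1/2}$ and $\int\|f\|_{L^1}ds\le C$, the noise contributes $o(1)$. Inserting the four estimates into (22) completes the proof. ∎

## 7 Appendix

### 7.1 Proof of Proposition 5

Here we write $z=x_1$ and $R=a^mb^n$.

#### 7.1.1 Behavior at infinity

Both $a$ and $b$ are subsolutions of heat equations, so (9) gives $a,b\le C(1+|z|)$.

Fix a point with $z\ge2$, and let $Q_r$ be the cylinder of radius $r$ around it. The mean value inequality and (9) give $a\le Cz^{-1/k}$ in $Q_{z/2}$. Testing the equation for $a$, and using also $R\le Cz^k$, we get

$$r^{-d}\int_{Q_r}R\le C\min(z^{-1/k},r^2z^k)\qquad\text{for }r\le z/4 .$$

Let $\Pi$ be the heat potential of $R1_{Q_{z/4}}$ with diffusion constant $D_B$. Summing over dyadic $r$ gives $\Pi\le Cz^{-1/k}\log z$ at the center. The function $b-x_1/D_B+\Pi$ is caloric in $Q_{z/4}$, and its mean absolute value there is $O(z^{-1/k})$. Hence $|b-z/D_B|\le Cz^{-1/k}\log z$ at the center.

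The side $z<0$ is symmetric. We conclude that

$$a-z_-/D_A\ \text{ and }\ b-z_+/D_B\ \text{ are bounded and tend to }0\text{ uniformly as }|z|\to\infty.\tag{23}$$

#### 7.1.2 Uniqueness

We use the sliding method [3]. Let $(a,b)$ and $(a',b')$ be nonnegative entire solutions that satisfy (23). They are uniformly continuous, by (23) and parabolic estimates. For $y>0$ put $p=a'(\cdot-ye_1)-a$ and $q=b-b'(\cdot-ye_1)$. Then

$$(\partial_s-D_A\Delta)p=-c_1p+c_2q,\qquad(\partial_s-D_B\Delta)q=c_1p-c_2q,$$

with locally bounded $c_1,c_2\ge0$. The pair $(p,q)$ tends uniformly to $(y/D_A,0)$ as $z\to-\infty$ and to $(0,y/D_B)$ as $z\to+\infty$.

Suppose that, for some $z_0$,

$$p\ge0\ \text{ for }z\le z_0,\qquad q\ge0\ \text{ for }z\ge z_0.\tag{24}$$

Then $p_-$ is a bounded subsolution of the heat equation in $\{z>z_0\}$. It vanishes at $z_0$ and uniformly at infinity. The maximum principle for bounded ancient subsolutions in slabs gives $p\ge0$ everywhere. In the same way $q\ge0$ everywhere.

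For large $y$, (24) holds with $z_0=y/2$. Let $y^*$ be the infimum of the $y>0$ for which $p,q\ge0$, and suppose that $y^*>0$. Take $y=y^*$. If $\inf_{z\le0}p$ and $\inf_{z\ge0}q$ were both positive, (24) would hold for a smaller $y$. So one of them is zero, say the first.

A minimizing sequence has bounded $z$. Translate along it in $s,x_2,\dots,x_d$ and pass to a limit. We obtain two solutions satisfying (23) for which $p,q\ge0$ and $p$ vanishes at a point. By the strong maximum principle $p$ vanishes at all earlier times. This contradicts its limit $y^*/D_A$ as $z\to-\infty$.

Thus $y^*=0$, so $a\le a'$ and $b\ge b'$. Exchanging the two solutions shows that they are equal.

In particular, a solution satisfying (23) is invariant under translations in $s,x_2,\dots,x_d$. Then $D_Bb-D_Aa$ is affine, and it equals $z$ by (23). So $(a,b)$ solves (3). Conversely, every nonnegative solution of (3) satisfies (8) and (23), and is therefore unique. ∎

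### 7.2 Proof of Lemma 12

By scaling we may assume that $Q$ has radius one.

First let $u\in L^2(Q)$ solve $\partial_s(u/\mathcal D^0)=\Delta u$. This equation is invariant under translations in $s,x_2,\dots,x_d$. After mollifying in these variables, the energy inequalities bound all derivatives in these variables in $L^2_{\rm loc}$ by $C\|u\|_Q$. The equation then bounds their first two $x_1$ derivatives. By Sobolev's inequality, $u$ is Lipschitz in $\frac12Q$ with constant $C\|u\|_Q$. Fix $\sigma$ so small that $\|u-y\|_{\sigma Q}\le\frac\theta2\|u\|_Q$ for all such $u$.

If the lemma fails for this $\sigma$, there are solutions with
$$\|u_i\|_Q=1,\qquad\|e_i\|_Q\to0,\qquad\mathcal D_i\to\mathcal D^0\text{ in measure},\qquad\|u_i-y_i\|_{\sigma Q}\ge\theta.$$
Along a subsequence $u_i$ converges weakly to a solution $u$ of the equation above, with $\|u\|_Q\le1$. We obtain a contradiction once we show that the convergence is strong in $\sigma Q$.

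Put $\tilde u=u_i-u$, $\tilde e=e_i+u(1/\mathcal D_i-1/\mathcal D^0)$ and $\tilde\omega=\tilde u/\mathcal D_i+\tilde e$. Then $\partial_s\tilde\omega=\Delta\tilde u$. In $L^2(Q)$, $\tilde e\to0$ strongly, while $\tilde u,\tilde\omega\to0$ weakly.

Let $\beta$ be a smooth probability density with compact support in the time interval of $Q$. Let $v_0$ be the Newtonian potential with $\Delta v_0=\int\beta(s')\tilde\omega(\cdot,s')\,ds'$ in the unit ball, and put

$$v(x,s)=v_0(x)+\int\beta(s')\int_{s'}^s\tilde u(x,r)\,dr\,ds'.$$

Then $\partial_sv=\tilde u$, $\Delta v=\tilde\omega$, and $v\to0$ weakly. By interior elliptic estimates and compact embedding, $v$ and $\nabla v$ tend to zero in $L^2_{\rm loc}(Q)$.

Let $\zeta\in C_c^\infty(Q)$ equal one on $\sigma Q$, and put $V=\zeta v$. Then $V_s/\mathcal D_i-\Delta V\to0$ in $L^2$. Since $\iint V_s\Delta V=0$, we have

$$\iint V_s^2/\mathcal D_i=\iint V_s\,(V_s/\mathcal D_i-\Delta V).$$

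Hence $V_s\to0$ in $L^2$, and $V_s=u_i-u$ in $\sigma Q$. ∎
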